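\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\bCP}{\overline{\mathbf{CP}}{}^2}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\title{An Exact Gluing Formula for the\\ Relative Yamabe Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the gluing theorem of Akutagawa and Botvinnik in all dimensions $n\geq 5$. Cut a compact manifold along a two-sided hypersurface. Under two topological conditions, neither of which can be omitted, the relative Yamabe invariants of the pieces determine the sign of the invariant of the whole, and also its value when that is non-positive. For doubles the conditions always hold. Hence the doubling inequality of Akutagawa and Botvinnik is an equality, and the doubling conjecture of Rosenberg and Weinberger is true, for every $n\geq5$. We show that both statements are false for $n=4$.
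\end{abstract}

\section{Introduction}\label{int}
{\bf \ref{int}.1. General setting.} Manifolds are smooth and need not be connected or orientable. Let $W$ be compact, $n=\dim W\geq3$. For a metric $g$ on $W$, let $R_g$ be the scalar curvature and $H_g$ the mean curvature of $\p W$, normalized so that $H=n-1$ for the unit ball. We write psc for positive scalar curvature. Put
$$
E_g(u)=\int_W\Big(\tfrac{4(n-1)}{n-2}|du|^2+R_gu^2\Big)+2\int_{\p W}H_gu^2,
\qquad
Y_{[g]}(W)=\inf_{u\neq0}\frac{E_g(u)}{\|u\|^2_{2n/(n-2)}}.
$$
The number $Y_{[g]}(W)$ depends only on the conformal class $[g]$, see \cite{Esc}. For a conformal class $C$ on $\p W$, Akutagawa and Botvinnik \cite{AB1} introduced the {\it relative Yamabe invariants}
$$
Y(W,\p W;C)=\sup_{[g|_{\p W}]=C}Y_{[g]}(W),\qquad Y(W,\p W)=\sup_C Y(W,\p W;C).
$$
For closed $W$ this is the Yamabe invariant $Y(W)$. If the components of $W$ have invariants $Y_j$, then, as in \cite{Kob}, H\"older's inequality shows that the invariant of $W$ is
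\begin{equation}\label{union}
\min_jY_j\ \ \mbox{if all } Y_j\geq0,\qquad -\Big(\sum_{Y_j<0}|Y_j|^{n/2}\Big)^{2/n}\ \ \mbox{otherwise.}
\end{equation}

\head{\ref{int}.2. Gluing and doubling.} The gluing theorem \cite[Theorem 5.1]{AB1} says that positivity of the relative invariant survives gluing along a common boundary carrying a positive conformal class. For the double $DN$ of a manifold $N$, the same paper proves \cite[Corollary 6.3]{AB1}
\begin{equation}\label{ABineq}
2^{2/n}\,Y(N,\p N)\leq Y(DN)\qquad\mbox{if } Y(N,\p N)\leq0 .
\end{equation}
Both results pass from the pieces to the whole. We study the opposite direction.

The condition $Y(N,\p N)>0$ means that $N$ has a psc-metric with $H>0$. It implies $Y(DN)>0$, by Gromov and Lawson \cite{GL1}. The converse is the {\it doubling conjecture} of Rosenberg and Weinberger \cite[Conjecture 7.1]{RW}, who proved it for $n\geq6$ under strong assumptions on fundamental groups. For $n=3$ it follows from work of Carlotto and Li \cite{CL}, see \cite{Fre}.

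The best result we know for $n\geq5$ is due to Frenck \cite[Theorems A and B]{Fre}. He assumes that $N$ is oriented and that the fundamental group of each boundary component maps onto a retract of $\pi_1N$. He needs a further cohomological condition if $N$ is not spin but its universal cover is. For disconnected $\p N$ he needs $n\leq11$, apart from one special case. His paper leaves the case $n=4$ open. We know of no earlier converse to (\ref{ABineq}) for $n\geq5$ when the invariants are negative.

\section{Overview of the results}\label{results}
{\bf \ref{results}.1. The gluing formula.} Let $X$ be a compact connected $n$-manifold, and let $C$ be a conformal class on $\p X$, which may be empty. Let $M\subset\Int X$ be a non-empty closed two-sided hypersurface. Cutting $X$ along $M$ gives a manifold $W$ with $\p W=\p X\sqcup M\sqcup M$. Define
$$
Y(X|M;C)=\sup_{C_0}\,Y(W,\p W;C\sqcup C_0\sqcup C_0),
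$$
where $C_0$ runs over all conformal classes on $M$. By (\ref{union}) this is expressed through the invariants of the components of $W$.

\begin{Proposition}\label{easy}
For every $n\geq3$ we have $Y(X,\p X;C)\geq Y(X|M;C)$.
\end{Proposition}

This contains the gluing theorem, with no positivity assumption on $C_0$, and it contains (\ref{ABineq}). It is only a variation on the argument of \cite{AB1}, and we claim no novelty for it. Our main result is the converse.

\begin{Theorem}\label{main}
Let $n\geq5$. Assume that for every component $W'$ of $W$
\begin{enumerate}
\item[{\bf (a)}] the homomorphism $\pi_1W'\to\pi_1X$ is injective, and
\item[{\bf (b)}] if the universal cover of $W'$ is spin, then so is the universal cover of $X$.
\end{enumerate}
Then $Y(X,\p X;C)>0$ if and only if $Y(X|M;C)>0$. If $Y(X,\p X;C)\leq0$, then
$$
Y(X,\p X;C)=Y(X|M;C).
$$
\end{Theorem}

\noindent{\bf Remark.} Condition (a) holds if each component of $M$ is $\pi_1$-injective in $X$, and (b) holds if $X$ is spin. Section \ref{notes} shows that neither condition can be omitted, and that equality can fail for positive values.

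\begin{Corollary}\label{geod}
In the situation of Theorem \ref{main}, let $X$ be closed and admit a psc-metric. Then $X$ has a psc-metric for which $M$ is totally geodesic.
\end{Corollary}

Frenck \cite[Theorem E]{Fre} makes $M$ minimal, with additional control of the metric, when $M$ is connected and $\pi_1M\to\pi_1X$ is split injective. He assumes $n\leq 11$ if $M$ does not separate.

\head{\ref{results}.2. Doubles.} For a double, (a) and (b) are automatic.

\begin{Corollary}\label{double}
Let $N$ be any compact connected manifold with $\p N\neq\emptyset$ and $n\geq5$.
\begin{enumerate}
\item[{\bf (1)}] $DN$ has a psc-metric if and only if $N$ has a psc-metric with $H>0$.
\item[{\bf (2)}] If $Y(N,\p N)\leq0$, then $Y(DN)=2^{2/n}\,Y(N,\p N)$.
\item[{\bf (3)}] More generally, let $\p N=M_0\sqcup M_1$ with $M_0\neq\emptyset$, let $X$ be the double along $M_0$, and put $y=\sup_{C_0}Y(N,\p N;C_0\sqcup C_1)$. Then $Y(X,\p X;C_1\sqcup C_1)$ is positive if $y>0$, and equals $2^{2/n}y$ otherwise.
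\end{enumerate}
\end{Corollary}

\head{\ref{results}.3. Dimension four.} Let $\mathcal E_k$ be an Enriques surface blown up at $k$ points, and put $N_k=\mathcal E_k\setminus\Int D^4$.

\begin{Theorem}\label{four}
For all large $k$, the double $DN_k$ has a psc-metric, but $N_k$ has no psc-metric with $H\geq0$. Thus the doubling conjecture, equality in {\rm(\ref{ABineq})}, and Theorem \ref{main} all fail for $n=4$.
\end{Theorem}

\head{\ref{results}.4. The method.} One would like to replace $M$ by a hypersurface of least area. Such a hypersurface may be singular, and smoothing it towards either side destroys the match between the two boundary metrics. Instead we enlarge both sides to smooth mean convex domains $\Omega_1$, $\Omega_2$ that overlap in a thin region $V$. Then $V$ is mean convex as well. In the folded manifold $\Omega_1\cup(-V)\cup\Omega_2$, each seam is therefore mean convex from both sides. Surgery then restores the original pieces. Working in covering spaces of $X$ removes the need for a retraction of fundamental groups.

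Several ingredients are borrowed. Disjointness of least area hypersurfaces in covers goes back to Freedman, Hass and Scott \cite{FHS}. Smoothing singular mean convex boundaries is an idea of Gromov \cite{Gro}. The combination of the surgery theorems of \cite{GL2} and \cite{LM} is used for the doubling problem in \cite{RW,Fre}, and \cite{Fre} also cuts along area minimizers.

Section \ref{glue} collects the gluing and surgery lemmas. Section \ref{walls} constructs the overlapping domains, and Section \ref{proof} proves Theorem \ref{main} and its corollaries. Section \ref{dim4} treats dimension four, and Section \ref{notes} discusses the hypotheses.

\section{Gluing and surgery}\label{glue}
{\bf \ref{glue}.1. Gluing.} Fix $a\geq0$. A metric satisfies condition $(R_a)$ if
$$
R_g>0\quad(\mbox{for } a=0),\qquad \|\min(R_g,0)\|_{L^{n/2}}<a\quad(\mbox{for } a>0).
$$

\begin{Lemma}\label{adm}
$Y(W,\p W;C)>-a$ if and only if some metric inducing $C$ satisfies $(R_a)$ and $H>0$.
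\end{Lemma}
\begin{proof}
The ``if'' part follows from the Sobolev and H\"older inequalities. Conversely, let $Y_{[g]}(W)>-a$. On each component we choose a conformal metric with $H=0$. If the Yamabe constant of the component is positive, we arrange $R>0$ by means of the first eigenfunction. Otherwise we take a Yamabe minimizer, which has constant $R\leq0$ \cite{Esc}. By (\ref{union}) the result satisfies $(R_a)$. A small conformal change makes $H>0$.
\end{proof}

\begin{Lemma}\label{seam}
Let $X$ be obtained from $(W,g)$ by identifying two disjoint unions $M_\pm$ of boundary components by an isometry. Let $C$ be the class induced on $\p X$. Then
$$
Y(X,\p X;C)\geq\inf\big\{E_g(u)\ \big|\ \|u\|_{2n/(n-2)}=1,\ u|_{M_+}=u|_{M_-}\big\}.
$$
In particular, $Y(X,\p X;C)>-a$ if $g$ satisfies $(R_a)$, $H_g|_{M_+}+H_g|_{M_-}\geq0$, and $H_g\geq0$ on $\p X$.
\end{Lemma}
\begin{proof}
We use a simple form of the approximation trick \cite[Theorem 4.6]{AB1}. A conformal factor equal to $1$ on $\p W$ does not change the infimum, so we may assume $H_g=0$. Near $M_\pm$ write $g=dr^2+g_r$. Then $\tr_{g_0}\dot g_0=0$. Take a cut-off function $w$ with $w=1$ near $0$ and $w=0$ on $[1,\infty)$, and put
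$$
g^\delta=dr^2+q_r,\qquad q_r=g_r+w(r/\delta)(g_0-g_r).
$$
The scalar curvature of $g^\delta$ is $R_{q_r}+\frac34|\dot q_r|^2-\frac14(\tr\dot q_r)^2-\tr\ddot q_r$. The first three terms are bounded as $\delta\to0$. So is the last, because $\tr_{q_r}\dot g_r=O(r)$ and $\tr_{q_r}(g_0-g_r)=O(r^2)$.

Hence $g^\delta\to g$ uniformly and $R_{g^\delta}\to R_g$ in $L^{n/2}$. It follows that $|E_{g^\delta}(u)-E_g(u)|\leq o(1)\|u\|_{H^1}^2$. Minimizing sequences are bounded in $H^1$, so the infima converge. The metric $g^\delta$ is a product near $M_\pm$. It thus defines a smooth metric on $X$, whose Yamabe constant is the infimum for $g^\delta$. For the last assertion, note that the boundary terms of the original $E_g(u)$ have non-negative sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{easy}]
A conformal class on $W$ that induces $C_0$ on both copies of $M$ contains a metric for which these copies are isometric. The infimum in Lemma \ref{seam} is at least $Y_{[g]}(W)$.
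\end{proof}

\head{\ref{glue}.2. Surgery.} We use two classical theorems.
\begin{enumerate}
\item[(GL)] \cite{GL2,SY} Surgery on an interior sphere of codimension $\geq3$ can be performed inside any neighborhood of the sphere on which $R>0$. One keeps $R>0$ there and leaves the metric unchanged elsewhere.
\item[(LM)] \cite[Theorem 3.1]{LM} Let a disk $D$, $1\leq\dim D\leq n-2$, be attached orthogonally from outside to a boundary component of a domain $\Omega$ in a Riemannian $n$-manifold. Suppose $H>0$ on that component. Then a handle with core $D$ can be attached to $\Omega$, inside any neighborhood of $D$, keeping $H>0$.
\end{enumerate}
For closed manifolds and $a>0$, the next lemma is due to Petean and Yun \cite{PY}.

\begin{Lemma}\label{surg}
The inequality $Y(W,\p W;C)>-a$ is preserved by interior surgeries of codimension $\geq3$.
\end{Lemma}
\begin{proof}
Take a metric as in Lemma \ref{adm}. If $a=0$, apply (GL). If $a>0$, let $\rho$ be the distance to the surgery sphere, and multiply the metric by $(1-L\rho^2w(\rho/\delta))^{4/(n-2)}$. For large fixed $L$ the new scalar curvature is positive on the sphere. It stays bounded as $\delta\to0$, and it changes only where $\rho<\delta$. So $(R_a)$ persists for small $\delta$, and (GL) applies.
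\end{proof}

\begin{Lemma}\label{thin}
Let $Z^n$ be obtained from $\Sigma\times[0,1]$ by attaching handles of index $\leq n-2$ to $\Sigma\times\{1\}$, where $\Sigma$ is closed. Let $h$ be a metric on $\Sigma=\Sigma\times\{0\}$ and let $\epsilon>0$. Then $Z$ has a psc-metric that induces $h$ on $\Sigma$, with $H>-\epsilon$ on $\Sigma$ and $H>0$ on $\p Z\setminus\Sigma$.
\end{Lemma}
\begin{proof}
For large $L$ and then small $r_1$, the metric $dr^2+(1+\epsilon r/n-Lr^2)h$ on $\Sigma\times[0,r_1]$ has these properties. We add the handles one at a time. For a $0$-handle take a small spherical cap.

Otherwise extend the metric over the handle, with the core $D$ orthogonal to the boundary. Multiply it by $(1-L\chi\rho^2)^{4/(n-2)}$. Here $\rho=\dist(\cdot,D)$, and $\chi\geq0$ is supported close to $D$, vanishes near the old domain, and equals $1$ at the points of $D$ where $R\leq0$. For large $L$ we get $R>0$ along $D$, hence near $D$. Now apply (LM).
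\end{proof}

\section{Overlapping mean convex domains}\label{walls}
{\bf \ref{walls}.1. Setting.} Let $X$ and $M$ be as in Section \ref{results}, and let $g$ be a metric on $X$ with $H_g>0$. Conditions (a) and (b) are not used in this section.

Let $\tilde X$ be the universal cover, with deck group $\Gamma$. A {\it wall} is a component of the preimage of $M$. A {\it chamber} is a component of the complement of the walls. Each wall divides $\tilde X$ into two halves. A {\it side} $s$ is a wall together with one of its closed halves, denoted $A^0_s$. The opposite side is $\bar s$. We write $s\perp t$ if $A_s^0\cap A_t^0=\emptyset$. For a chamber $v$, let $S(v)$ be the set of sides $s$ whose wall is adjacent to $v$ and for which $v\not\subset A_s^0$. Distinct $s,t\in S(v)$ satisfy $s\perp t$.

Let $\Gamma_s$ and $\Gamma_v$ be the stabilizers, and put $X_s=\tilde X/\Gamma_s$, $X_v=\tilde X/\Gamma_v$. Since $M$ is two-sided, no element of $\Gamma$ takes $s$ to $\bar s$. We have $\Gamma_s=\Gamma_{\bar s}$, and $\Gamma_s\subset\Gamma_v$ for $s\in S(v)$. The wall of $s$ descends to a copy $M_s\subset X_s$ of a component of $M$. The closure of $v$ descends to a copy $W_v\subset X_v$ of a component of $W$. Both inclusions are surjective on $\pi_1$.

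All families indexed by sides are $\Gamma$-equivariant. We write $[s]$ and $[v]$ for the orbits, which are finite in number. We identify $\Gamma_s$-invariant subsets of $\tilde X$ with subsets of $X_s$, and measure their volume $|\cdot|$ and perimeter $\Per$ in $\Int X_s$. For such sets $\p$ denotes the topological frontier.

In any cover of $X$, let $\rho$ be the distance to the boundary and put $U_r=\{\rho<r\}$. Fix $r_0$ such that $U_{3r_0}$ is a collar, disjoint from $M$, on which $\Delta\rho<0$. Constants $c>0$ and those in $O(\cdot)$ depend only on $(X,g,M)$.

\begin{Proposition}\label{overlap}
For every small $\delta>0$ there are closed domains $K_s$ with smooth frontier, open sets $B_s\supset K_s$, and smooth functions $\phi_s$ supported in $B_s$, such that
\begin{enumerate}
\item[{\bf (i)}] $K_s\triangle A_s^0$ and $B_s\triangle A_s^0$ are relatively compact in $X_s$ and miss $U_{r_0}$;
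\item[{\bf (ii)}] $B_s\cap B_t=\emptyset$ if $s\perp t$ or $t=\bar s$;
\item[{\bf (iii)}] $\|\phi_s\|_{C^2}=O(\delta)$, and $\p K_s$, as the boundary of the complement of $K_s$, has $H>0$ for the metric $e^{2\phi_s}g$;
\item[{\bf (iv)}] $|X_s\setminus(K_s\cup K_{\bar s})|=O(\delta)$.
\end{enumerate}
\end{Proposition}

We use the following standard facts on sets of finite perimeter \cite{Mag}. The constants are uniform over all covers of $X$, and $r$ is small.
\begin{enumerate}
\item[(P1)] Suppose $\Per(F)\leq\Per(F\setminus B)+|F\cap B|$ for all balls $B\subset B_r(x)$ centered at $x$. If $|F\cap B_{r/2}(x)|>0$, then $|F\cap B_r(x)|\geq cr^n$. If a set and its complement both have volume $\geq cr^n$ in $B_r(x)$, then its perimeter in $B_r(x)$ is at least $c'r^{n-1}$.
\item[(P2)] Suppose $\Per(F)\leq\Per(F')+\Lambda|F\triangle F'|$ for all local modifications $F'$. Then $F$ has a closed representative for which $\p F$ is the support of the perimeter measure. Outside a closed $\mathcal H^{n-1}$-null set, $\p F$ is a $C^1$ hypersurface. A point at which a ball contained in $F$ touches $\p F$ is regular, since the tangent cone there is a half-space. If $F$ locally minimizes $\Per(F)-\int_F\beta$ with $\beta$ smooth, the regular part is smooth and has $H=\beta$.
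\end{enumerate}

\head{\ref{walls}.2. Almost minimizing walls that do not cross.}

\begin{Lemma}\label{nest}
For each $\lambda\in(0,1]$ there are closed sets $A_s$, normalized as in {\rm(P2)}, such that
\begin{enumerate}
\item[{\bf (i)}] $A_s\triangle A_s^0$ is relatively compact in $X_s$ and misses $U_{2r_0}$, and $A_{\bar s}$ is the closure of the complement of $A_s$;
\item[{\bf (ii)}] $\Per(A_s)\leq\operatorname{Area}(M)$, and $\Per(A_s)\leq\Per(F)+\lambda|F\triangle A_s|$ for every $F\subset X_s$ that agrees with $A_s$ on $U_{r_0}$;
\item[{\bf (iii)}] $|A_s\cap A_t|=0$ if $s\perp t$.
\end{enumerate}
\end{Lemma}
\begin{proof}
{\bf Step 1.} Let $d_s$ be the signed distance to the wall of $s$, negative inside $A_s^0$, and put $\theta_s=\lambda\tanh d_s$. Minimize
$$
J_s(F)=\Per(F)+\int_{X_s}(\chi_F-\chi_{A_s^0})\,\theta_s=\Per(F)+\int_{F\triangle A_s^0}|\theta_s|
$$
among the sets $F\subset X_s$ that agree with $A_s^0$ on $U_{r_0}$. A minimizer exists, by compactness in $L^1_{\rm loc}$ and lower semicontinuity. Since $J_{\bar s}(X_s\setminus F)=J_s(F)$, we may choose the minimizers $A_s$ equivariantly, with $A_s$ and $A_{\bar s}$ complementary. Property (ii) follows, and $D=A_s\triangle A_s^0$ has finite volume.

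For almost every $r<3r_0$, the divergence theorem for $\nabla\rho$ on $D\cap U_r$ gives
$$
\mathcal H^{n-1}(D\cap\{\rho=r\})\leq\Per(A_s;U_r).
$$
So replacing $A_s$ by $A_s^0$ on $U_r$ does not increase the perimeter. It strictly decreases the integral term unless $|D\cap U_r|=0$. Hence $D$ misses $U_{2r_0}$.

By (P1), each point of $\p A_s$ is the center of a ball of fixed radius containing a definite amount of perimeter. So $\p A_s$ is compact. The set $D$ has finite volume and compact frontier, so it is relatively compact. This proves (i).

\head{Step 2.} For $s\perp t$ put $D_{st}=A_s\cap A_t\subset\tilde X$. By (i), $D_{st}$ lies within a uniformly bounded distance of both walls, and it misses $U_{r_0}$. Hence there is an $m$ such that every unit ball meets at most $m$ of the sets $D_{st}$. Define
$$
u_s=\chi_{A_s}-\frac1m\sum_{t\perp s}\chi_{D_{st}},\qquad
\mu_{st}=|D\chi_{A_s\setminus A_t}|-|D\chi_{A_s}|.
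$$
The function $u_s$ is $\Gamma_s$-invariant and takes values in $[0,1]$. It equals $\chi_{A_s}$ on $U_{r_0}$ and outside a compact subset of $X_s$. Locally it is a convex combination of $\chi_{A_s}$ and the functions $\chi_{A_s\setminus A_t}$. Therefore, as measures on $\tilde X$,
$$
|Du_s|-|D\chi_{A_s}|\leq\frac1m\sum_{t\perp s}\mu_{st}.
$$
Submodularity of the perimeter gives $\mu_{st}+\mu_{ts}\leq0$.

Extend $J_s$ to functions, using $\int|Du|$ for the perimeter. By the coarea formula, $J_s(u_s)=\int_0^1J_s(\{u_s>\tau\})\,d\tau\geq J_s(A_s)$. For a locally finite equivariant family of measures $\nu_s$, the sum $\sum_s\nu_s$ descends to $X$ and has total mass $\sum_{[s]}\nu_s(X_s)$. Summing over the orbits and symmetrizing in $s,t$, we obtain
$$
0\leq\sum_{[s]}\big(J_s(u_s)-J_s(A_s)\big)\leq-\frac1{2m}\int_X\ \sum_{s\perp t}(\theta_s+\theta_t)\,\chi_{D_{st}}.
$$
For $s\perp t$ we have $d_s+d_t>0$ everywhere. Indeed, this is clear outside $A_s^0\cup A_t^0$, and a path from one of these halves meets its own wall before it reaches the other half. So $\theta_s+\theta_t>0$, and (iii) follows.
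\end{proof}

\head{\ref{walls}.3. Smoothing.} The next lemma is a version of Gromov's smoothing \cite{Gro}. We prove it by Richberg's patching method.

\begin{Lemma}\label{smooth}
Let $F$ be a closed set in a Riemannian manifold, with compact frontier in the interior of the manifold, and let $\lambda>0$. Assume that wherever a ball contained in $F$ touches $\p F$, the frontier is a smooth boundary with $H\geq\lambda$. Let $d$ be the distance to the complement of $F$. Then for all small $t>0$ there is a closed domain with smooth frontier and $H>0$ that lies between $\{d\geq3t\}$ and $\{d\geq t\}$.
\end{Lemma}
\begin{proof}
Let $\mathcal Q$ be the set of quadratic forms with negative trace on every hyperplane. It is an open convex cone, stable under adding negative semidefinite forms.

Let $x$ lie in the compact set $\mathcal B=\{t\leq d\leq3t\}$, and let $y\in\p F$ be a nearest point. Bend $\p F$ slightly outwards near $y$, keeping its tangent plane at $y$, so that $x$ is not a focal point. The distance $\sigma$ to the bent hypersurface is smooth near $x$, with $\sigma\geq d$ and $\sigma(x)=d(x)$. For small $t$ the Riccati equation gives $\Delta\sigma(x)\leq-\lambda/2$. Comparison with $\dist(\cdot,y)$ gives $\nabla^2\sigma(x)\leq2/t$. For $L>2n/t$, any $n-1$ eigenvalues of $\nabla^2\sigma-L\,d\sigma^2$ at $x$ therefore have negative sum.

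Thus $f=-e^{-Ld}$ is touched from above at $x$ by $f_x=-e^{-L\sigma}$, whose Hessian lies in $\mathcal Q$ on a closed ball $\bar B_{r_x}(x)$. Add to $f_x$ a small positive multiple of $\dist(\cdot,x)^2-r_x^2/2$. Now $f_x<f$ near $x$, $f_x>f$ on the boundary of the ball, and $f_x\geq f-\eta$ for a prescribed $\eta>0$.

Finitely many of the sets $\{f_x<f\}$ cover $\mathcal B$. Let $\tilde f$ be a regularized minimum \cite[Lemma I.5.18]{Dem} of the corresponding $f_x$, each used only on its own ball. No $f_x$ contributes near the boundary of its ball, so $\tilde f$ is smooth near $\mathcal B$. A regularized minimum is concave and non-decreasing in its arguments, with partial derivatives summing to $1$. Hence $\nabla^2\tilde f\in\mathcal Q$. Also $|\tilde f-f|\leq2\eta$.

For small $\eta$, choose a regular value $b$ of $\tilde f$ close to $-e^{-2Lt}$. The required domain is $\{d>3t\}\cup\{x\in\mathcal B\mid\tilde f(x)\geq b\}$. Its frontier has mean curvature $-\tr(\nabla^2\tilde f|_{\ker d\tilde f})/|\nabla\tilde f|>0$.
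\end{proof}

\head{\ref{walls}.4. Proof of Proposition \ref{overlap}.} Fix a small $\delta$ with $10\delta<r_0$. Take the sets $A_s$ of Lemma \ref{nest}, with $\lambda=\delta^{n+3}$. Fix a side $s$, work in $X_s$, and put $A=A_{\bar s}$, $d=\dist(\cdot,A)$. We shall enlarge $A$ to a mean convex domain $A^+$. If $\p A=\emptyset$, take $A^+=A$ and $\phi_s=0$.

By (P1) and Lemma \ref{nest}(ii), $\p A$ is covered by $O(\delta^{1-n})$ balls of radius $\delta$. So
\begin{equation}\label{tube}
\mbox{the $6\delta$-neighborhood of $\p A$ has volume $O(\delta)$.}
\end{equation}

\head{Step 1. A variational problem.} Choose a smooth $\phi_s$ with values in $[0,\delta^3]$, equal to $0$ on $\{d\leq\delta\}$ and to $\delta^3$ on $\{d\geq2\delta\}$, with $\|\phi_s\|_{C^2}=O(\delta)$. Primes will refer to the metric $e^{2\phi_s}g$.

There is an open set $G$ with $A\subset G\subset\{d<\delta\}$ and $\Per(G)\leq\Per(A)+\lambda$. To construct it, cover the singular set of $\p A$ by finitely many small balls of total perimeter $<\lambda/2$. Move $\Int A$ for a short time by a flow that points outwards along the remaining compact regular part of $\p A$. Then add the balls.

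Let $\beta\geq0$ be smooth, compactly supported in $G$, and equal to $1$ near $\p A$. Let $\mathcal O$ be the union of the open $\delta$-balls centered in $\{d\geq5\delta\}$. For a large constant $\Lambda$, let $F$ minimize
$$
\Per'(F)-\int_{F\setminus A}(\lambda+\Lambda\beta)\,d\mathrm{vol}'
\qquad\mbox{subject to}\quad A\subset F\subset X_s\setminus\mathcal O .
$$
Comparison with $G$, together with (\ref{tube}), gives
\begin{equation}\label{comp}
\Per'(F)+\Lambda\int_{X_s\setminus F}\beta\ \leq\ \Per(A)+O(\lambda).
\end{equation}

\head{Step 2. The constraints are inactive.} Adding a ball in $\{d<4\delta\}$ to $F$ cannot decrease $\Per'$. So (P1) applies there to the complement of $F$. By (\ref{comp}), this complement has volume $O(1/\Lambda)$ in $\{\beta=1\}$. Hence $F$ contains a neighborhood of $A$ once $\Lambda$ is large.

Suppose next that a point $y\in\bar{\mathcal O}$ lies in the support of the perimeter measure of $F$. On $B_\delta(y)$ we have $d>3\delta$, so $\beta=0$ and $\phi_s=\delta^3$. Parts of $F$ may be removed there, so (P1) gives $|F\cap B_\delta(y)|\geq c\delta^n$. Also $B_\delta(y)\cap\mathcal O$ contains a ball of radius $\delta/2$, which misses $F$. Hence $\Per(F;B_\delta(y))\geq c\delta^{n-1}$. By Lemma \ref{nest}(ii) and (\ref{tube}),
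$$
\Per'(F)\geq\Per(F)+c\delta^{n+2}\geq\Per(A)-O(\lambda)+c\delta^{n+2}.
$$
For small $\delta$ this contradicts (\ref{comp}).

\head{Step 3.} Thus $\p F$ is compact and avoids both obstacles. By (P2), Lemma \ref{smooth} applies to $F$ in the metric $e^{2\phi_s}g$. It gives a smooth domain $A^+$ with $H'>0$ and
$$
A\subset\Int A^+,\qquad A^+\subset\{d\leq5\delta\}.
$$
Let $K_s$ be the closure of the complement of $A^+$, and put $B_s=\Int A_s$. Do this for one side in each orbit and extend equivariantly. Properties (i) and (ii) follow from Lemma \ref{nest}, and (iii) holds by construction. The set $X_s\setminus(K_s\cup K_{\bar s})$ lies within $5\delta$ of $\p A_s$, so (iv) follows from (\ref{tube}). \hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{proof}
{\bf \ref{proof}.1. Bordism over a cover.} Let $\hat X$ be a connected cover of $X$. A {\it manifold over} $\hat X$ is a manifold $P$ with a map $f:P\to\hat X$ and a stable isomorphism $TP\cong f^*T\hat X$. Domains in $\hat X\times[0,1]$ and their boundaries are examples. A manifold over $X_s$ is also one over $X_v$ for $s\in S(v)$. We write $-P$ for the reversed structure, and $P\sim P'$ for bordism over $\hat X$ relative to the boundary.

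Let $\dim P\geq5$. A $0$-sphere or circle in $P$ with a null-homotopy in $\hat X$ can be killed by an interior surgery over $\hat X$ \cite[Chapter 1]{Wa2}. This has the following consequence.
\begin{enumerate}
\item[(T1)] Let $P$ be compact, and let $P_0\subset\p P$ be a connected submanifold with $\pi_1P_0\to\pi_1\hat X$ onto. After interior surgeries over $\hat X$, $P$ is connected and $\pi_1P_0\to\pi_1P$ is onto.
\end{enumerate}
Indeed, first connect $P$. Then kill the elements $p_iq_i^{-1}$, where the $p_i$ generate $\pi_1P$ and $q_i\in\pi_1P_0$ has the same image in $\pi_1\hat X$ as $p_i$. We also use a theorem of Wall \cite[Theorem 3]{Wa1}.
\begin{enumerate}
\item[(T2)] Let $P$ be a compact connected cobordism starting at $P_0$, trivial along $\p P_0$. If $(P,P_0)$ is $r$-connected and $r\leq\dim P-4$, then $P$ is built on $P_0$ with handles of index $>r$.
\end{enumerate}
The next lemma is the usual bordism argument, compare \cite{RS}. It is the only place where (a) and (b) enter.

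\begin{Lemma}\label{bord}
Assume the hypotheses of Theorem \ref{main}. Give $W_v$ a structure over $X_v$ whose map is homotopic to the inclusion. If $P\sim W_v$, then $W_v$ is obtained from $P$ by interior surgeries of codimension $\geq3$ and by adding disjoint spheres.
\end{Lemma}
\begin{proof}
Let $Q^{n+1}$ be the bordism. By (a), $\pi_1W_v\to\pi_1X_v$ is an isomorphism. So by (T1) we may assume that $Q$ is connected and $\pi_1W_v\cong\pi_1Q$. Then $\pi_2(Q,W_v)$ is a finitely generated module over the group ring, and $\pi_2Q$ maps onto it.

We can lift generators to classes in $\pi_2Q$ on which $w_2(Q)$ vanishes. If $\tilde X$ is spin, this is automatic, since $TQ$ is stably pulled back from $X_v$. If not, (b) provides a sphere in $W_v$ with $w_2\neq0$, which we add where necessary.

These classes are represented by disjoint embedded spheres with trivial normal bundles. Surgery on them makes $(Q,W_v)$ $2$-connected. Since $n+1\geq6$, (T2) shows that $Q$ is built on $W_v$ with handles of index $\geq3$. Dually, it is built on $P$ with handles of index $\leq n-2$.
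\end{proof}

\head{\ref{proof}.2. The construction.} By Proposition \ref{easy} it suffices to prove, for every $a\geq0$, that
$$
Y(X,\p X;C)>-a\quad\Longrightarrow\quad Y(X|M;C)>-a .
$$
Lemma \ref{adm} gives a metric $g$ on $X$ inducing $C$, with $(R_a)$ and $H_g>0$. Apply Proposition \ref{overlap} to it.

\head{Step 1. The pieces.} Put $\Sigma_s=\p K_s/\Gamma_s$ and
$$
\Omega_v=\Big(\tilde X\setminus\bigcup_{s\in S(v)}\Int K_s\Big)\Big/\Gamma_v,\qquad
V_s=V_{\bar s}=\big(\tilde X\setminus\Int(K_s\cup K_{\bar s})\big)\big/\Gamma_s .
$$
Give them the metrics $\exp(2\sum_{s\in S(v)}\phi_s)g$ and $\exp(2\phi_s+2\phi_{\bar s})g$. By (i) and (ii), they are compact smooth manifolds, possibly empty. The boundary of $V_s$ is $\Sigma_s\sqcup\Sigma_{\bar s}$. The boundary of $\Omega_v$ consists of $\p X\cap W_v$ and one $\Sigma_s$ for each $\Gamma_v$-orbit in $S(v)$. Near $\Sigma_s$ both metrics equal $e^{2\phi_s}g$, and near $\p X$ the metric is $g$. All boundaries have $H>0$.

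Take one $\Omega_v$ for each orbit of chambers and one $V_s$ for each orbit of walls. We claim that their disjoint union satisfies $(R_a)$ for small $\delta$. For $a=0$ this follows from (iii).

Let $a>0$. By (iv), the $V_s$ have volume $O(\delta)$. Outside a set of volume $O(\delta)$, $\Omega_v$ is the quotient of a subset of $\bigcap_{s\in S(v)}K_{\bar s}$, where the metric is $g$. These intersections are disjoint for distinct chambers $v,v'$. Indeed, choose $s\in S(v)$ with $v'\subset A_s^0$ and $t\in S(v')$ with $v\subset A_t^0$. Then $t=\bar s$ or $\bar s\perp\bar t$, and (ii) applies. So these parts of the $\Omega_v$ together inject into $X$. The scalar curvature is bounded on the rest, and the claim follows. We now fix $\delta$.

\head{Step 2. Bordisms.} Let $K_s^1$ be $A_s^0$ minus a thin open collar of its wall. Its frontier descends to a parallel copy $M_s'$ of $M_s$. With $K_s^1$ in place of $K_s$, Step 1 would give $W_v^+$, which is $W_v$ with external collars, and the cylinder $M_s\times[-1,1]$.

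Choose smooth functions $f_s^0,f_s^1:X_s\to[-2,1]$, with $0$ as a regular value, such that
$$
K_s=\{f_s^0\geq0\},\qquad K_s^1=\{f_s^1\geq0\}.
$$
We take $f_s^0=-2$ outside $B_s$ and $f_s^1=-2$ outside $\Int A_s^0$. We take both functions equal to $1$ or $-2$ except close to the respective frontiers. If $s\perp t$ or $t=\bar s$, then $f_s^i+f_t^i\leq-1$ for $i=0,1$.

Put $f_s=(1-\tau)f_s^0+\tau f_s^1$ on $X_s\times[0,1]$. Perturb it slightly, on a compact subset of the interior, so that $0$ is a regular value. The domains $\{f_s\geq0\}$ in $\tilde X\times[0,1]$ are disjoint whenever $s\perp t$ or $t=\bar s$. The hypersurface $Z_s=\{f_s=0\}$ is a compact cobordism over $X_s$ from $\Sigma_s$ to $M_s'$. Applying the formulas of Step 1 to these domains gives compact bordisms
\begin{equation}\label{rel}
\begin{array}{ll}
P_v:=\Omega_v\cup\bigcup Z_s\ \sim\ W_v^+ &\mbox{over } X_v,\\[1mm]
T_s:=Z_s\cup V_s\cup Z_{\bar s}\ \sim\ M_s\times[-1,1]\quad &\mbox{over } X_s .
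\end{array}
\end{equation}
Here one $Z_s$ is attached to each boundary part $\Sigma_s$ of $\Omega_v$.

\head{Step 3. Metrics on the cobordisms.} The map $\pi_1M_s'\to\pi_1X_s$ is onto. By (T1) we may modify $Z_s$ so that $(Z_s,M_s')$ is $1$-connected, and (\ref{rel}) remains true. Since $n\geq5$, (T2) shows that $Z_s$ is built on $M_s'$ with handles of index $\geq2$. Dually, it is built on $\Sigma_s$ with handles of index $\leq n-2$.

Apply Lemma \ref{thin} with the metric induced on $\Sigma_s$ in Step 1, and with $\epsilon$ smaller than all the mean curvatures found there. This gives a psc-metric on $Z_s$, which we use on both copies of $Z_s$ in (\ref{rel}).

\head{Step 4. The fold.} Choose one side $s$ for each orbit of walls. Attach $-T_s$ to $\bigsqcup_{[v]}P_v$ by identifying the ends $M_s'$ of the two copies of $Z_s$. Call the result $P'=\bigsqcup_{[v]}P_v'$.

Its boundary consists of $\p X$ and, for each chosen $s$, two copies of $M_{\bar s}'$. These two are ends of copies of the same Riemannian manifold $Z_{\bar s}$. They therefore carry the same metric, and these metrics define a conformal class $C_0$ on $M$.

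Every seam in $P'$ is an isometry along which the two mean curvatures have positive sum. The remaining boundary has $H>0$. The pieces together satisfy $(R_a)$, because the $Z_s$ have $R>0$. Lemma \ref{seam} gives
$$
Y(P',\p P';C\sqcup C_0\sqcup C_0)>-a .
$$
By (\ref{rel}), $P_v'$ is bordant over $X_v$, relative to the boundary, to $W_v^+$ with cylinders $-(M_s\times[-1,1])$ attached. The collars identify this manifold with $W_v$, and its map to $X_v$ is homotopic to the inclusion. Adding a round sphere preserves the inequality, so Lemmas \ref{bord} and \ref{surg} yield
$$
Y(W,\p W;C\sqcup C_0\sqcup C_0)>-a .
$$
This proves Theorem \ref{main}. \hfill$\Box$

\head{\ref{proof}.3. The corollaries.}

\begin{proof}[Proof of Corollary \ref{double}]
It is enough to prove (3). The folding map $q:X\to N$ is a retraction onto either half, which gives (a). The manifold $X$ is part of the rounded boundary of $N\times[-1,1]$, so $TX$ is stably isomorphic to $q^*TN$. If $w_2(N)$ vanishes on $\pi_2N$, then $w_2(X)$ vanishes on $\pi_2X$. This is (b). By (\ref{union}), $Y(X|M_0;C_1\sqcup C_1)$ equals $y$ if $y>0$, and $2^{2/n}y$ otherwise. Now apply Theorem \ref{main}.
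\end{proof}

\begin{proof}[Proof of Corollary \ref{geod}]
We use the deformation theorem of B\"ar and Hanke \cite[Section 3]{BH}. Let a psc-metric induce $h$ on a boundary component, and let $k$ be a symmetric tensor there with $\tr_hk\leq H$. For all large $L$, the metric can be changed in any neighborhood of that component to a psc-metric of the form $dr^2+h-2rk-Lr^2h$ near it.

Run the construction with $a=0$. Using tensors $k$ and $-k$ on the two sides, we smooth the seams of $P'$ without changing the metric near $\p P'$. By Lemma \ref{bord} and (GL), $W$ then has a psc-metric with $H>0$ that induces the same metric on both copies of $M$. Apply the theorem once more with $k=0$, and glue.
\end{proof}

\section{Dimension four}\label{dim4}
{\bf \ref{dim4}.1. The double is psc.} We have $\pi_1\mathcal E_1=\mathbf Z/2$, the signature of $\mathcal E_1$ is $-9$, and its universal cover is not spin. The same is true of the psc-manifold $\big((S^2\times S^2)/\pm1\big)\#9\bCP$.

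By Kreck's stable classification \cite{Kre}, closed oriented $4$-manifolds with fundamental group $\pi$ and non-spin universal cover are determined, up to connected sums with copies of $S^2\times S^2$, by the signature and the fundamental class in $H_4(\pi;\mathbf Z)$. The latter group vanishes for $\pi=\mathbf Z/2$. So for some $r$ the manifold
$$
T=\mathcal E_1\#r(S^2\times S^2)\cong\mathcal E_0\#r\CP\#(r+1)\bCP
$$
has a psc-metric. For $k\geq2r+1$ we have
$$
DN_k=\mathcal E_k\#(-\mathcal E_k)\cong T\#(-T)\#(k-2r-1)(\CP\#\bCP),
$$
which has a psc-metric by (GL).

\head{\ref{dim4}.2. The half is not.} Let $Z$ be a closed connected oriented $4$-manifold with $b^+(Z)>1$ and a non-zero Seiberg--Witten invariant. We use three known results.
\begin{enumerate}
\item[(S1)] (Fr{\o}yshov \cite[Theorem 1.1]{Fro}) If a closed orientable hypersurface $S\subset Z$ admits a psc-metric, then $H^2(Z;\mathbf Q)\to H^2(S;\mathbf Q)$ is zero.
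\item[(S2)] (Chen \cite[Theorem 1.2]{Chen}) If $Z'\subset Z$ is a compact connected smooth domain with $b^+(Z')>0$, then $\Int Z'$ has no complete metric of uniformly positive scalar curvature.
\item[(S3)] (Akutagawa--Botvinnik \cite{AB2}, see also \cite[Theorem A]{FK}) Suppose a compact manifold has a psc-metric with minimal boundary, inducing a positive conformal class on the boundary. Then it has a psc-metric that is a product near the boundary.
\end{enumerate}

Suppose that $N_k$ has a psc-metric with $H\geq0$. After a small conformal change, $H>0$. The universal cover $Z=K3\#2k\bCP$ of $\mathcal E_k$ is K\"ahler with $b^+(Z)=3$, so it has a non-zero Seiberg--Witten invariant \cite{Wit}. The cover $\tilde N_k$ is $Z$ minus two balls $D_1,D_2$, which the orientation preserving deck involution $\tau$ exchanges.

Minimize the perimeter among subsets of $\tilde N_k$ that contain a fixed thin collar of $\p D_1$ and miss its image under $\tau$. As in Step 1 of Lemma \ref{nest}, the constraint is inactive. So the frontier of a minimizer is a smooth two-sided stable minimal hypersurface in the interior.

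Let $A$ be a minimizer of least volume. The complement of $\tau A$ is also a minimizer, and by submodularity so is $A\setminus\tau A$. Hence $|A\cap\tau A|=0$. By the maximum principle, components of $\p A$ and $\tau\p A$ are disjoint or equal. Thus $S=\p A\cup\tau\p A$ is a smooth $\tau$-invariant hypersurface. By stability, each component of $S$ has a positive conformal class \cite{SY}.

Since $Z$ is simply connected, each component of $S$ separates it. Let $Z_j$ be the closures of the components of $Z\setminus S$. By (S1) and Poincar\'e duality, the Mayer--Vietoris map $H_2(Z;\mathbf Q)\to H_1(S;\mathbf Q)$ vanishes. So $H_2(Z;\mathbf Q)$ is spanned by the mutually orthogonal images of the groups $H_2(Z_j;\mathbf Q)$, and
$$
\sum_jb^+(Z_j)=3 .
$$
The involution $\tau$ matches the pieces in $A\cup D_1$ with those in $\tau A\cup D_2$. Together these contribute an even number to the sum. Hence some other piece $Z_0$ has $b^+(Z_0)>0$.

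This piece lies in $\Int\tilde N_k$, so it has a psc-metric with minimal boundary of positive conformal class. Apply (S3) and attach cylindrical ends. We obtain a complete metric of uniformly positive scalar curvature on $\Int Z_0$, contradicting (S2). This proves Theorem \ref{four}. \hfill$\Box$

\section{Notes on the hypotheses}\label{notes}
{\bf \ref{notes}.1. Condition (a).} Let $X=S^n$, and let $M$ consist of two parallel copies of an embedded torus $T^{n-1}$. Condition (b) holds. One component of $W$ is $T^{n-1}\times[0,1]$, whose double $T^n$ has no psc-metric \cite{GL1}. By Proposition \ref{easy} and (\ref{union}), $Y(X|M)\leq0<Y(X)$.

\head{\ref{notes}.2. Condition (b).} Let $n\geq5$ and $N=K3\times T^{n-4}$. Let $P$ be the non-trivial linear $S^{n-2}$-bundle over $S^2$. Put $X=N\#P$, and let $M$ be the separating sphere. Condition (a) holds.

The universal cover of $X$ is not spin, and $X$ is oriented bordant over $T^{n-4}$ to the psc-manifold $(16\bCP\times T^{n-4})\sqcup P$. So $Y(X)>0$ by the bordism theorem \cite[Theorem 4.1]{RS}. The double $N\#(-N)$ of $N\setminus\Int D^n$ is spin and maps to $T^{n-4}$ with non-zero $\hat A$-degree. It therefore has no psc-metric \cite{GL1}, and $Y(X|M)\leq0$.

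\head{\ref{notes}.3. Positive values and dimension three.} Relative invariants never exceed that of the hemisphere, which is $2^{-2/n}Y(S^n)$ \cite{Esc}. For the equator $M\subset S^n$ we thus have $0<Y(S^n|M)<Y(S^n)$. So in the positive range the equality of Theorem \ref{main} is false in general, and we determine only the sign.

Our surgery arguments do not apply for $n=3$, and we do not treat the exact formula there. For the doubling conjecture itself, the known case $n=3$, Corollary \ref{double} and Theorem \ref{four} give a complete answer: in dimension $n\geq3$ it holds if and only if $n\neq4$.

\end{document}
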